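\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fi}{\mathfrak{i}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\vpi}{\varpi}
\newcommand{\ve}{\varepsilon}
\newcommand{\af}{\mathrm{af}}
\newcommand{\Wp}{W_{\af}^{\ge 0}}
\newcommand{\QLS}{\mathrm{QLS}}
\newcommand{\SLS}{\mathbb{B}^{\frac{\infty}{2}}}
\newcommand{\pair}[2]{\langle #1,\,#2\rangle}
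\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gch}{gch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\renewcommand{\labelenumi}{{\rm(\arabic{enumi})}}

\begin{document}

\title{\Large\bf Coherence theorem for semi-infinite flag manifolds \\
and a realization of quantum $K$-theory \\ by coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
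Let $G$ be a simply-connected simple algebraic group over $\BC$, and let
$\bQ$ denote its semi-infinite flag manifold, a non-Noetherian scheme that is
singular in general. The equivariant $K$-group of $\bQ$, introduced by Kato,
Naito, and Sagaki, is a module of formal sums whose relations are read off
from graded characters. We prove that the structure sheaves of $\bQ$ and of all
its Schubert varieties are coherent, and that the Iwahori-equivariant sheaves
of finite type on $\bQ$ form an abelian category. We then show that the
Grothendieck group of this category is a direct product indexed by the Schubert
classes, and that classes in it can be computed from graded characters.
Combined with a theorem of Kato, this realizes the torus-equivariant quantum
$K$-theory of $G/B$, including its completion in the Novikov variables, as the
Grothendieck group of the equivariant coherent sheaves on $\bQ$.
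\end{abstract}

\section{Introduction.}

In \cite{KNS}, Kato, Naito, and Sagaki began the $K$-theoretic Schubert calculus
of the semi-infinite flag manifold. The setting is as follows. Let $G$ be a
simply-connected simple algebraic group over $\BC$ with Lie algebra $\Fg$, and
let $\BW(\lambda)$ be the global Weyl module over $\Fg[z]$ with dominant
highest weight $\lambda\in P^{+}$. The semi-infinite flag manifold is the scheme
\[
\bQ=\Proj R,\qquad R=\bigoplus_{\lambda\in P^{+}}\BW(\lambda)^{*}.
\]
An Iwahori subgroup $\bI\subset G[\![z]\!]$ acts on it, and the orbit closures
$\bQ(x)$ are indexed by a subset $\Wp$ of the affine Weyl group. The
Pieri-Chevalley formula of \cite{KNS} expands $[\CO_{\bQ(x)}(\lambda)]$ in the
classes $[\CO_{\bQ(y)}]$. It rests on a character identity supplied by standard
monomial theory for semi-infinite Lakshmibai-Seshadri (LS for short) paths.
A finite form of this identity, in terms of quantum LS paths, was obtained by
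Naito, Nomoto, and Sagaki \cite{NNS}. Kato \cite{Kat2} then identified the
$K$-group of $\bQ$ with the equivariant quantum $K$-theory $QK_{T}(G/B)$.
This identification has become a basic tool in quantum $K$-theory; see, for
example, \cite{MNS}.

The $K$-group in these papers is not defined as the Grothendieck group of the
coherent sheaves on $\bQ$. Its elements are formal infinite sums, and the class
of a sheaf is found by comparing graded characters of cohomology groups. The
obstacle is that $\bQ$ is not locally Noetherian, so that the kernel of a map of
vector bundles need not, a priori, be of finite type. For Kashiwara's thick flag
manifold this difficulty is absent, because that scheme is covered by spectra of
polynomial rings, which are coherent (see \cite{KS}, \cite{VV}). In general $\bQ$
has no such charts. For $G=SL_{3}$, it is the locus $x(z)\cdot y(z)=0$ in a
product of two copies of $\mathbb{P}(\BC^{3}[\![z]\!])$; it is defined by
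infinitely many equations, and is singular where $x(0)=y(0)=0$. To our knowledge,
the coherence of $\CO_{\bQ}$ has not been established in the literature.

In this paper we remove this obstacle, in all types. Our first result
(Theorem~\ref{thm:coh}) is that $\CO_{\bQ(x)}$ is a coherent sheaf of rings for
every $x$, and that every equivariant quasi-coherent subsheaf of an equivariant
sheaf of finite type is coherent. Hence the $\bI$-equivariant sheaves of finite
type form an abelian category $\Coh^{\bI}(\bQ)$. Our second result
(Theorem~\ref{thm:K}) computes its ordinary Grothendieck group:
\[
K_{0}(\Coh^{\bI}(\bQ))=\prod_{x\in\Wp}\BZ[P]\,[\CO_{\bQ(x)}].
\]
No completion is imposed on the left-hand side. The same formula holds with
coefficients in $\BZ[P][q^{\pm1}]$ when loop rotation is included. Our third result
(Theorem~\ref{thm:ch}) is that the class of the sheaf attached to an arbitrary
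finitely generated equivariant graded $R$-module is given by the asymptotic
expansion of its graded character. Thus the character method of \cite{KNS}
computes classes in a Grothendieck group.

As an application, the character identities of \cite{KNS} and \cite{NNS} become
identities between classes of coherent sheaves (Corollary~\ref{cor:PC}), and
Kato's theorem yields an isomorphism (Corollary~\ref{cor:QK})
\[
QK_{T}(G/B)\;\cong\;K_{0}(\Coh^{\bI}(\bQ)).
\]
Under it, Schubert classes correspond to structure sheaves of Schubert varieties.
The Novikov variables, and quantum multiplication by the line bundles
$\CO(-\vpi_{i})$, are induced by exact functors. The character identities and the
comparison with Gromov-Witten theory are quoted here, not reproved. What is new is
the coherence theorem and the identification of the formal $K$-group with a
Grothendieck group.

The proof of coherence uses symmetry in place of local charts. We first show that
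$\bQ(x)$ is cut out in $\bQ$ by finitely many linear forms. This is an analogue of
Ramanathan's theorem \cite{Ra}, and we prove it by a method that is standard for Weyl
modules, namely freeness together with factorization at distinct points
(cf.\ \cite{CP}, \cite{Kat1}). Equivariant forms of Cohen's theorem \cite{Co} and of
the Hilbert basis theorem then show that $\bQ$ is locally Noetherian with respect to
each congruence subgroup of $G[\![z]\!]$; for a topological relative of the second
step, see \cite{ESS}. This suffices, since finitely many elements of $R$ are always
fixed by some congruence subgroup. The argument does not decide whether the ring $R$
itself is coherent (see Remark~\ref{rem:cone}).

The plan of the paper is the following. Section~\ref{sec:review} fixes notation and
collects the results that we quote on Weyl modules, semi-infinite flag manifolds, and
quantum $K$-theory. Section~\ref{sec:main} begins with the statements of the main
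results. We next study the ideals of Schubert varieties, and prove some lemmas on
rings with an action of a solvable group. The remaining subsections contain the
proofs of the three theorems and their corollaries.

\section{Global Weyl modules and semi-infinite flag manifolds.}
\label{sec:review}

\subsection{Algebraic groups and current algebras.}

Let $B$ and $B^{-}$ be opposite Borel subgroups of $G$, and set $T:=B\cap B^{-}$.
We write $\alpha_{i}$, $\alpha_{i}^{\vee}$, $\vpi_{i}$, $i\in I$, for the simple
roots, simple coroots, and fundamental weights, $\theta$ for the highest root, and
$W$ for the Weyl group. We set
\[
P:=\bigoplus_{i}\BZ\vpi_{i},\quad P^{+}:=\sum_{i}\BZ_{\ge0}\vpi_{i},\quad
Q^{+}:=\sum_{i}\BZ_{\ge0}\alpha_{i},\quad
Q^{\vee,+}:=\sum_{i}\BZ_{\ge0}\alpha_{i}^{\vee}.
\]
Let $\delta$ be the null root, and set $\alpha_{0}:=\delta-\theta$ and
$Q_{\af}^{+}:=Q^{+}+\BZ_{\ge0}\alpha_{0}$. Let $\Wp$ be the set of elements
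$x=wt_{\xi}$ of the affine Weyl group with $w\in W$ and $\xi\in Q^{\vee,+}$.
For such an $x$, we have $x\lambda=w\lambda-\pair{\lambda}{\xi}\delta$ for
$\lambda\in P$, and we set
\[
|x|:=\sum_{i\in I}\pair{\vpi_{i}}{\xi}.
\]

Let $\bI\subset G[\![z]\!]$ be the inverse image of $B^{-}$ under evaluation at $z=0$,
and set $\Fi:=\Lie(B^{-})\oplus z\Fg[z]$, which is a Lie algebra over $\BC[z]$. Let
$\ti{\bI}:=\bI\rtimes\BC^{*}$ be the extension by loop rotation, normalized so that $z$
has weight $-\delta$. The character groups of $\bI$ and $\ti{\bI}$ are $P$ and
$P\oplus\BZ\delta$, respectively; $\BC_{\gamma}$ denotes the one-dimensional module
with character $\gamma$. We write $\ch$ for characters of $T\times\BC^{*}$, with
$q:=e^{\delta}$. For $n\ge1$, let $G_{n}\subset\bI$ be the kernel of
$G[\![z]\!]\to G(\BC[z]/(z^{n}))$.

\begin{rem}
The papers \cite{FMO}, \cite{KNS}, \cite{Kat2} use $B$ in place of $B^{-}$. We transport
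their results by the Chevalley involution, and label line bundles so that the sections
of $\CO(\lambda)$ are dual to a module of highest weight $\lambda$. Our formulas differ
from those of \cite{KNS} by $e^{\gamma}\mapsto e^{-\gamma}$ for
$\gamma\in P\oplus\BZ\delta$, and by $\CO(\lambda)\mapsto\CO(-w_{\circ}\lambda)$, where
$w_{\circ}\in W$ is the longest element.
\end{rem}

\subsection{Global Weyl modules and their Demazure submodules.}

For $i\in I$, let $W(\vpi_{i})$ be the local Weyl module over $\Fg[z]$. It is
finite-dimensional and $\BZ_{\ge0}$-graded, and is generated by a highest weight vector
$v_{i}$ of degree $0$; its $T$-weights lie in $\vpi_{i}-Q^{+}$, and the weight $\vpi_{i}$
has multiplicity one. Fix $N\ge1$ such that $z^{N}\Fg[z]$ annihilates every
$W(\vpi_{i})$. We set $\BW(\vpi_{i}):=W(\vpi_{i})\otimes\BC[Z]$, where $Z$ has degree $1$
and $X\otimes p(z)\in\Fg[z]$ acts as $X\otimes p(z+Z)$.

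For $\lambda=\vpi_{i_{1}}+\cdots+\vpi_{i_{m}}\in P^{+}$, we set
\[
\BT(\lambda):=\BW(\vpi_{i_{1}})\otimes\cdots\otimes\BW(\vpi_{i_{m}}).
\]
This is a free module of finite rank over $S_{\lambda}:=\BC[Z_{1},\dots,Z_{m}]$, and
$\Fg[z]$ acts $S_{\lambda}$-linearly. Let $\FS_{\lambda}$ be the group of permutations of
equal tensor factors, and let $A_{\lambda}\subset S_{\lambda}$ be its ring of invariants,
which is a polynomial ring. Fix a representative $\dot{w}\in G$ of each $w\in W$. For
$x=wt_{\xi}\in\Wp$, we set
\[
v_{x,\lambda}:=\bigotimes_{k=1}^{m}
 \bigl(\dot{w}v_{i_{k}}\otimes Z^{\pair{\vpi_{i_{k}}}{\xi}}\bigr),\qquad
\BW_{x}(\lambda):=U(\Fi)v_{x,\lambda}\subset\BT(\lambda),
\]
and $\BW(\lambda):=\BW_{e}(\lambda)=U(\Fg[z])v_{e,\lambda}$. The element
$w\alpha_{i}^{\vee}\otimes z^{n}$ multiplies $v_{x,\lambda}$ by the power sum
$\sum_{k:\,i_{k}=i}Z_{k}^{n}$. Hence $\BW_{x}(\lambda)$ is an $A_{\lambda}$-submodule of
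$\BT(\lambda)$, and $\BW_{x}(\lambda)\subset\BW(\lambda)$. The group $\FS_{\lambda}$ fixes
$\BW(\lambda)$ pointwise. The weights of $\BW_{x}(\lambda)$ lie in $x\lambda-Q_{\af}^{+}$,
and $x\lambda$ has multiplicity one.

The module $\BW(\lambda)$ is the global Weyl module, and the $\BW_{w}(\lambda)$, $w\in W$,
are the generalized global Weyl modules. Note that $\BW_{wt_{\xi}}(\lambda)$ is the product
of $\BW_{w}(\lambda)$ with the monomial
$\prod_{k}Z_{k}^{\pair{\vpi_{i_{k}}}{\xi}}\in A_{\lambda}$.

\begin{thm}[{\cite[Theorem~A and Sect.~3]{FMO}; see also \cite{Kat1}}]\label{thm:free}
For all $\lambda\in P^{+}$ and $x\in\Wp$, the $A_{\lambda}$-module $\BW_{x}(\lambda)$ is
free of finite rank.
\end{thm}

The character formulas below are needed only for Corollaries~\ref{cor:PC} and \ref{cor:QK}.
Let $\QLS(\lambda)$ be the finite set of quantum LS paths of shape $\lambda$. To
$\eta\in\QLS(\lambda)$ and $w\in W$ are attached $\wt(\eta)\in P$,
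$\deg_{w\lambda}(\eta)\in\BZ_{\le0}$, $\iota(\eta,w)\in W$, and $\zeta(\eta,w)\in Q^{\vee,+}$;
see \cite[Sects.~2.5 and 3.1]{NNS}. One sets
$\gch_{w\lambda}\QLS(\lambda):=\sum_{\eta}q^{\deg_{w\lambda}(\eta)}e^{\wt(\eta)}$.
Also, for $x\in\Wp$, let $\SLS_{\succeq x}(\lambda)$ be the Demazure crystal of semi-infinite
LS paths of shape $\lambda$, and let $\iota(\pi,x)\in\Wp$ be the initial direction of
$\pi\in\SLS_{\succeq x}(\lambda)$ with respect to $x$; see \cite[Sects.~2 and 3]{KNS}. We have
$\wt(\pi)\in\lambda-Q_{\af}^{+}$, and the map $\pi\mapsto\iota(\pi,x)$ has finite fibers.

\begin{thm}\label{thm:known}
Let $\lambda,\mu\in P^{+}$ and $x=wt_{\xi}\in\Wp$. Then
\begin{gather}
\ch\BW_{x}(\lambda)=q^{-\pair{\lambda}{\xi}}\,\gch_{w\lambda}\QLS(\lambda)
 \prod_{i\in I}\prod_{k=1}^{\pair{\lambda}{\alpha_{i}^{\vee}}}(1-q^{-k})^{-1},
 \label{eq:ch}\\
\begin{split}
&\gch_{w(\lambda+\mu)}\QLS(\lambda+\mu)\\
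&\qquad=\sum_{\eta\in\QLS(\lambda)}
 e^{\wt(\eta)}q^{\deg_{w\lambda}(\eta)-\pair{\mu}{\zeta(\eta,w)}}
 \gch_{\iota(\eta,w)\mu}\QLS(\mu),
\end{split}\label{eq:NNS}\\
\ch\BW_{x}(\lambda+\mu)=\sum_{\pi\in\SLS_{\succeq x}(\lambda)}
 e^{\wt(\pi)}\ch\BW_{\iota(\pi,x)}(\mu).\label{eq:KNS}
\end{gather}
\end{thm}

Equality \eqref{eq:ch} follows from \cite[Theorem~A]{FMO} and \cite[Sect.~5.1]{No}. Equality
\eqref{eq:NNS} is \cite[Corollary~3.3]{NNS}, and \eqref{eq:KNS} is the character form of the
standard monomial theory in \cite[Sect.~3]{KNS}.

\subsection{Semi-infinite flag manifolds.}
\label{subsec:Q}

Let $R_{\lambda}:=\BW(\lambda)^{*}$ be the restricted dual. The inclusions
$\BW(\lambda+\mu)\subset\BW(\lambda)\otimes\BW(\mu)$ make
$R:=\bigoplus_{\lambda\in P^{+}}R_{\lambda}$ a commutative algebra, generated by the
$R_{\vpi_{i}}$. The group $\ti{\bI}$ acts on $R$ \emph{rationally}; that is, every vector lies
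in a finite-dimensional submodule on which the group acts algebraically through a quotient of
finite type. The $P$-grading amounts to a commuting action of a second copy $T'$ of $T$.

We call $f\in R$ \emph{basic} if $f=\prod_{i\in I}f_{i}$ with $0\ne f_{i}\in R_{\vpi_{i}}$.
For such an $f$, the localization
\begin{equation}\label{eq:Laurent}
R_{f}=(R_{f})_{0}\,[\,f_{i}^{\pm1}\mid i\in I\,]
\end{equation}
is a Laurent polynomial ring over its part of degree $0\in P$. The separated scheme
$\bQ:=\Proj R$ is the union of the affine open sets $\Spec(R_{f})_{0}$, with $f$ basic. Since
$R$ has countable dimension over $\BC$, the Nullstellensatz holds for $R$ and the $R_{f}$:
every radical ideal is an intersection of kernels of homomorphisms to $\BC$. In particular,
every nonempty locally closed subset of $\bQ$ has a $\BC$-point.

Evaluation at the vectors $v_{x,\lambda}$ is an algebra homomorphism $R\to\BC$; it defines a
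point $p_{x}\in\bQ(\BC)$ fixed by $T\times\BC^{*}$. The ideal of the $(\bI\times T')$-orbit of
this homomorphism is the prime ideal
\[
J_{x}:=\bigoplus_{\lambda\in P^{+}}\BW_{x}(\lambda)^{\perp}.
\]
We set $R(x):=R/J_{x}$, so that $R(x)_{\lambda}=\BW_{x}(\lambda)^{*}$. The semi-infinite
Schubert variety $\bQ(x):=\Proj R(x)$ is the closure of $\bI p_{x}$.

\begin{thm}[{\cite[Theorem~1 and Sect.~4]{KNS}}]\label{thm:orbits}
We have $\bQ(\BC)=\bigsqcup_{x\in\Wp}\bI p_{x}$. Moreover, $p_{y}\in\bQ(x)$ if and only if
$y\succeq x$ in the semi-infinite Bruhat order.
\end{thm}

For $d\ge0$, let $R_{\vpi_{i}}^{\le d}$ be the space of linear forms that vanish on the part of
$\BW(\vpi_{i})$ of degree $>d$; it is finite-dimensional and $\ti{\bI}$-stable. Let
$V_{d}\subset\bQ$ be the union of the $\Spec(R_{f})_{0}$ for which
$f_{i}\in R_{\vpi_{i}}^{\le d}$ for all $i$. The open sets $V_{0}\subset V_{1}\subset\cdots$ are
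quasi-compact and $\ti{\bI}$-stable, and they cover $\bQ$. For $x=wt_{\xi}$,
\begin{equation}\label{eq:Vd}
p_{x}\in V_{d}\iff\pair{\vpi_{i}}{\xi}\le d\ \text{ for all $i\in I$}.
\end{equation}
In particular, a basic element lies in $J_{x}$ for all but finitely many $x$.

We will use two further remarks. First, the linear form $\phi_{x,i}\in R(x)_{\vpi_{i}}$ that takes
the coefficient of $v_{x,\vpi_{i}}$ is an $\ti{\bI}$-eigenvector, of weight $-x\vpi_{i}$.
Second, for $\xi\in Q^{\vee,+}$, multiplication by the monomials
$\prod_{k}Z_{k}^{\pair{\vpi_{i_{k}}}{\xi}}$ defines an $\ti{\bI}$-equivariant closed immersion
$\imath_{\xi}:\bQ\to\bQ$, which maps $\bQ(x)$ isomorphically onto $\bQ(xt_{\xi})$.

\subsection{Equivariant sheaves.}
\label{subsec:sheaves}

A commutative ring $A$ is \emph{coherent} if the kernel of every $A$-linear map
$A^{m}\to A^{n}$ is finitely generated. If a scheme $X$ is covered by spectra of coherent rings,
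then $\CO_{X}$ is coherent. In this case the coherent $\CO_{X}$-modules are exactly the finitely
presented ones, and they form an abelian category.

A $P$-graded $R$-module $M$ defines a quasi-coherent sheaf $\ti{M}$ on $\bQ$. We set
$M(\lambda)_{\mu}:=M_{\lambda+\mu}$, and write $\CO(\lambda)$ for the line bundle attached to
$R(\lambda)$. Let $H$ be one of the groups $\ti{\bI}$, $\bI$, $G_{n}$, and let $\CF$ be an
$H$-equivariant quasi-coherent sheaf on an $H$-stable quasi-compact open set $U\subset\bQ$.
The $T'$-torsor over $U$ is a quasi-compact open subset of $\Spec R$. Therefore
\[
\Gamma_{*}(U,\CF):=\bigoplus_{\lambda\in P}\Gamma(U,\CF\otimes\CO(\lambda))
\]
is a graded $R$-module with a compatible rational $H$-action, whose sheaf restricts to $\CF$ on
$U$. If $\CF$ is of finite type, then $\CF=\ti{M}|_{U}$ for a finitely generated $H$-stable graded
submodule $M\subset\Gamma_{*}(U,\CF)$. An equivariant quasi-coherent subsheaf $\CG\subset\CF$
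then comes from the $H$-stable submodule $M\cap\Gamma_{*}(U,\CG)$.

\subsection{Quantum $K$-theory.}

For $w\in W$, let $\CO^{w}$ be the structure sheaf of the closure of $B^{-}wB/B$ in $G/B$.
The small equivariant quantum $K$-ring of $G/B$ is the module
\[
QK_{T}(G/B)=\prod_{w\in W,\ \xi\in Q^{\vee,+}}\BZ[P]\,\mathsf{Q}^{\xi}[\CO^{w}],
\]
where the $\mathsf{Q}^{\xi}$ are the Novikov monomials, equipped with the quantum product $\star$.
The formal $K$-group of $\bQ$ used in \cite{Kat2} is the module of all formal sums of symbols
$\mathbf{o}_{x}$, $x\in\Wp$; we take the coefficients in $\BZ[P]$. For $\lambda\in P^{+}$, the
line bundle $\CO(\lambda)$ acts on it, compatibly with infinite sums, by the invertible operator
\begin{equation}\label{eq:Xi}
\Xi(\lambda)\,\mathbf{o}_{x}=\sum_{\pi\in\SLS_{\succeq x}(\lambda)}
 e^{-\wt(\pi)}\big|_{q=1}\ \mathbf{o}_{\iota(\pi,x)},
\end{equation}
which is the Pieri-Chevalley formula of \cite{KNS} at $q=1$.

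\begin{thm}[{\cite[Introduction and Sects.~3, 4]{Kat2}}]\label{thm:Kato}
The $\BZ[P]$-linear bijection given termwise by
$\mathsf{Q}^{\xi}[\CO^{w}]\mapsto\mathbf{o}_{wt_{\xi}}$ carries the operator
$[\CO_{G/B}(-\vpi_{i})]\star(\,\cdot\,)$ to $\Xi(\vpi_{i})^{-1}$ for every $i\in I$.
\end{thm}

\section{Main results and their proofs.}
\label{sec:main}

\subsection{Main results.}

\begin{thm}\label{thm:coh}\mbox{}
\begin{enumerate}
\item For every $x\in\Wp$ and every scheme $Y$ of finite type over $\BC$, the structure sheaf of
$\bQ(x)\times Y$ is coherent. In particular, $\CO_{\bQ}$ is coherent.
\item Let $n\ge1$, and let $\CF$ be a $G_{n}$-equivariant quasi-coherent sheaf of finite type on
$\bQ$. Then $\CF$ and all of its $G_{n}$-equivariant quasi-coherent subsheaves are coherent.
\end{enumerate}
\end{thm}

Let $H$ be $\bI$ or $\ti{\bI}$, and accordingly let $\Lambda_{H}$ be $\BZ[P]$ or $\BZ[P][q^{\pm1}]$.
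By Theorem~\ref{thm:coh}, the $H$-equivariant quasi-coherent sheaves of finite type on $\bQ$ are
coherent, and form an abelian category $\Coh^{H}(\bQ)$. Its Grothendieck group is a
$\Lambda_{H}$-module by $e^{\gamma}[\CF]:=[\BC_{\gamma}\otimes\CF]$.

Let $(a_{x})_{x\in\Wp}$ be any family in $\Lambda_{H}$. Write $a_{x}=a_{x}^{+}-a_{x}^{-}$ by
separating the positive and negative coefficients, and let $E_{x}^{\pm}$ be the direct sum of
one-dimensional modules with character $a_{x}^{\pm}$. Each $V_{d}$ meets only finitely many
$\bQ(x)$. Hence both direct sums in the following definition are coherent:
\begin{equation}\label{eq:sum}
\sum_{x}a_{x}[\CO_{\bQ(x)}]:=
\Bigl[\bigoplus_{x}E_{x}^{+}\otimes\CO_{\bQ(x)}\Bigr]-
\Bigl[\bigoplus_{x}E_{x}^{-}\otimes\CO_{\bQ(x)}\Bigr].
\end{equation}

\begin{thm}\label{thm:K}
For $H=\bI$ and for $H=\ti{\bI}$, formula \eqref{eq:sum} defines an isomorphism of
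$\Lambda_{H}$-modules
\[
\prod_{x\in\Wp}\Lambda_{H}\stackrel{\sim}{\longrightarrow}K_{0}(\Coh^{H}(\bQ)).
\]
\end{thm}

The next theorem determines the coefficients of a class. Let $\CM$ be the category of finitely
generated $P$-graded $R$-modules with a compatible rational $\ti{\bI}$-action preserving the
grading. Fix a real coweight $h$ with $\pair{\alpha_{i}}{h}>0$ for $i\in I$ and
$\pair{\theta}{h}<1$, and set
\[
\hgt(\gamma+k\delta):=\pair{\gamma}{h}+k\quad(\gamma\in P,\ k\in\BZ),\qquad
m(\mu):=\min_{i\in I}\pair{\mu}{\alpha_{i}^{\vee}}.
\]
Note that $\hgt$ is positive on $Q_{\af}^{+}\setminus\{0\}$.

\begin{dfn}
Let $c\in\BZ_{\ge1}$. A family $(g_{\mu})_{\mu\in P^{+}}$ of formal linear combinations of the
$e^{\gamma}$, $\gamma\in P\oplus\BZ\delta$, is \emph{$c$-small} if there is a constant $C$ such that
$\hgt(\gamma+\mu)\ge c\,m(\mu)-C$ whenever $e^{\gamma}$ occurs in $g_{\mu}$.
\end{dfn}

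\begin{thm}\label{thm:ch}
Let $M\in\CM$, and let $(a_{y})_{y\in\Wp}$ be a family in $\BZ[P][q^{\pm1}]$. The equality
$[\ti{M}]=\sum_{y}a_{y}[\CO_{\bQ(y)}]$ holds in $K_{0}(\Coh^{\ti{\bI}}(\bQ))$ if and only if,
for every $c\ge1$, the family
\begin{equation}\label{eq:asym}
\ch M_{\mu}-\sum_{|y|<c}a_{y}\ch R(y)_{\mu},\qquad\mu\in P^{+},
\end{equation}
is $c$-small.
\end{thm}

For $i\in I$, let $\tau_{i}$ be the operator on the Grothendieck group induced by the exact functor
$(\imath_{\alpha_{i}^{\vee}})_{*}$; it sends $[\CO_{\bQ(x)}]$ to
$[\CO_{\bQ(xt_{\alpha_{i}^{\vee}})}]$.

\begin{cor}\label{cor:PC}
Let $\lambda\in P^{+}$ and $x=wt_{\xi}\in\Wp$. In $K_{0}(\Coh^{\ti{\bI}}(\bQ))$, we have
\begin{align}
[\CO_{\bQ(x)}(\lambda)]
&=\sum_{\pi\in\SLS_{\succeq x}(\lambda)}e^{-\wt(\pi)}[\CO_{\bQ(\iota(\pi,x))}]\label{eq:PC1}\\
&=q^{\pair{\lambda}{\xi}}\prod_{i\in I}\prod_{k=1}^{\pair{\lambda}{\alpha_{i}^{\vee}}}
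 (1-q^{k}\tau_{i})^{-1}\notag\\
&\qquad\times\sum_{\eta\in\QLS(\lambda)}e^{-\wt(\eta)}q^{-\deg_{w\lambda}(\eta)}
 [\CO_{\bQ(\iota(\eta,w)t_{\xi+\zeta(\eta,w)})}],\label{eq:PC2}
\end{align}
where the inverses are expanded as power series in the $\tau_{i}$.
\end{cor}

\begin{cor}\label{cor:QK}
The assignment $\mathsf{Q}^{\xi}[\CO^{w}]\mapsto[\CO_{\bQ(wt_{\xi})}]$, extended by \eqref{eq:sum},
is an isomorphism of $\BZ[P]$-modules
\[
QK_{T}(G/B)\stackrel{\sim}{\longrightarrow}K_{0}(\Coh^{\bI}(\bQ)).
\]
It carries multiplication by $\mathsf{Q}^{\xi}$ to the map induced by $(\imath_{\xi})_{*}$, and
quantum multiplication by $[\CO_{G/B}(-\vpi_{i})]$ to the map induced by
$\CF\mapsto\CF\otimes\CO(-\vpi_{i})$.
\end{cor}

The proofs are given in Sections~\ref{subsec:prf1}--\ref{subsec:prf3}.

\subsection{Some lemmas concerning the ideals of Schubert varieties.}

Fix $x=wt_{\xi}\in\Wp$ and $\lambda=\vpi_{i_{1}}+\cdots+\vpi_{i_{m}}\in P^{+}$. We set
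\[
\BT_{x}(\lambda):=\bigotimes_{k=1}^{m}\BW_{x}(\vpi_{i_{k}})\subset\BT(\lambda),\qquad
\ve:=\prod_{k}Z_{k},\qquad D:=\prod_{k<l}(Z_{k}-Z_{l})^{2}.
\]
Then $\BT_{x}(\lambda)$ is an $S_{\lambda}$-submodule containing $\BW_{x}(\lambda)$, and $\ve$, $D$
are coprime elements of $A_{\lambda}$.

\begin{lem}\label{lem:generic}
For all sufficiently large $n$, we have
\begin{enumerate}
\item $\ve^{n}\,\BW(\lambda)\subset\BW_{x}(\lambda)$, and
\item $D^{n}\,\BT_{x}(\lambda)\subset S_{\lambda}\BW_{x}(\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend the action of $\Fg[z]$ on $\BT(\lambda)$ linearly to $\Fg\otimes S_{\lambda}[z]$. By the choice
of $N$, the ideal $\Fg\otimes(z-Z_{k})^{N}S_{\lambda}[z]$ acts as zero on the $k$-th tensor factor.

(1) The polynomial $\chi(z):=\prod_{k}(z-Z_{k})^{N}$ lies in $A_{\lambda}[z]$ and has constant term
$\pm\ve^{N}$. For $X\in\Fg$, the element $X\otimes\chi(z)$ annihilates $\BT(\lambda)$. Hence
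$\ve^{N}(X\otimes1)$ acts as an element of $\Fg\otimes zA_{\lambda}[z]$, and so preserves
$\BW_{x}(\lambda)$. Thus $\BW_{x}(\lambda)[\ve^{-1}]$ is a $\Fg[z]$-submodule of
$\BT(\lambda)[\ve^{-1}]$. It contains $v_{w,\lambda}$, hence $v_{e,\lambda}$, and hence $\BW(\lambda)$.
The assertion follows because $\BW(\lambda)$ is finitely generated over $A_{\lambda}$.

(2) Let $a=(a_{1},\dots,a_{m})\in\BC^{m}$ have distinct coordinates. The fiber of $\BT_{x}(\lambda)$ at
$a$ is the tensor product of the cyclic $\Fi$-modules
\[
F_{k}:=\BW_{x}(\vpi_{i_{k}})/(Z_{k}-a_{k})\BW_{x}(\vpi_{i_{k}}).
\]
Since $(z-a_{k})^{N}\equiv(z-Z_{k})^{N}$ modulo $Z_{k}-a_{k}$, and since $\Fi\otimes\BC[Z_{k}]$ preserves
$\BW_{x}(\vpi_{i_{k}})$, the ideal $(z-a_{k})^{N}\Fi$ annihilates $F_{k}$. By the Chinese remainder
theorem, the map $\Fi\to\bigoplus_{k}\Fi/(z-a_{k})^{N}\Fi$ is surjective. Therefore $\bigotimes_{k}F_{k}$
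is generated over $\Fi$ by the tensor product of the cyclic vectors, which is the image of
$v_{x,\lambda}$. So the finitely generated $S_{\lambda}$-module
$\BT_{x}(\lambda)/S_{\lambda}\BW_{x}(\lambda)$ has zero fiber at every point where $D\ne0$. It is
therefore annihilated by a power of $D$.
\end{proof}

\begin{prop}\label{prop:linear}
For every $x\in\Wp$, the spaces $J_{x}\cap R_{\vpi_{i}}$, $i\in I$, are finite-dimensional, and they
generate the ideal $J_{x}$.
\end{prop}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:generic}\,(1) for $\lambda=\vpi_{i}$. Let $J'$ be the
ideal generated by these spaces. The multiplication $\bigotimes_{k}R_{\vpi_{i_{k}}}\to R_{\lambda}$ is dual
to the inclusion $\BW(\lambda)\subset\BT(\lambda)$, and it maps $\BT_{x}(\lambda)^{\perp}$ onto
$J'\cap R_{\lambda}$. All of these spaces are graded with finite-dimensional pieces. Hence it is enough to
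prove that
\[
\BW(\lambda)\cap\BT_{x}(\lambda)=\BW_{x}(\lambda).
\]
Let $u$ belong to the left-hand side, and take $n$ as in Lemma~\ref{lem:generic}. Then
$\ve^{n}u\in\BW_{x}(\lambda)$, and $D^{n}u=\sum_{j}s_{j}u_{j}$ with $s_{j}\in S_{\lambda}$ and
$u_{j}\in\BW_{x}(\lambda)$. The group $\FS_{\lambda}$ fixes $D$, $u$, and the $u_{j}$. By averaging, we may
assume that $s_{j}\in A_{\lambda}$, so that $D^{n}u\in\BW_{x}(\lambda)$. Now the equality
$D^{n}(\ve^{n}u)=\ve^{n}(D^{n}u)$ holds in $\BW_{x}(\lambda)$, which is free over the polynomial ring
$A_{\lambda}$ by Theorem~\ref{thm:free}. Since $D$ and $\ve$ are coprime, we get
$\ve^{n}u\in\ve^{n}\BW_{x}(\lambda)$. As $\BT(\lambda)$ is torsion-free, it follows that
$u\in\BW_{x}(\lambda)$. The opposite inclusion is clear.
\end{proof}

\begin{lem}\label{lem:primes}
Let $f\in R$ be basic, and let $\Fp\subset R$ be an $(\bI\times T')$-stable prime ideal with $f\notin\Fp$.
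Then $\Fp=J_{x}$ for some $x\in\Wp$.
\end{lem}

\begin{proof}
By the Nullstellensatz, $\Fp$ is the intersection of the kernels of the homomorphisms $\psi:R\to\BC$ with
$\psi(\Fp)=0$ and $\psi(f)\ne0$. By Theorem~\ref{thm:orbits}, each such $\psi$ defines a point of some
orbit $\bI p_{x}$. Since $\Fp$ is stable, we have $\Fp\subset J_{x}\subset\ker\psi$; in particular,
$f\notin J_{x}$. Only finitely many $x$ have this last property. Hence $\Fp$ is a finite intersection of
ideals $J_{x}$ and, being prime, equals one of them.
\end{proof}

\subsection{Some lemmas concerning actions of solvable groups.}

In this subsection, $H$ is the semi-direct product of a torus and a pro-unipotent group $H_{u}$, and is the
limit of a sequence of surjections of connected solvable algebraic groups over $\BC$. Examples are
$\bI\times T'$, $\ti{\bI}\times T'$, and $G_{n}$. A \emph{congruence subgroup} is a closed normal subgroup $K$
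of $H$ such that $K\subset H_{u}$ and $H/K$ is of finite type. An \emph{$H$-algebra} is a commutative
$\BC$-algebra on which $H$ acts rationally by automorphisms. In a rational $H$-module, every finite set of
vectors is fixed by a congruence subgroup. By the Lie-Kolchin theorem, every finite-dimensional rational
$H$-module has a stable complete flag; so every nonzero rational $H$-module contains an eigenvector.

\begin{dfn}
Let $A$ be an $H$-algebra, and let $f\in A$ be any element, not necessarily an eigenvector. We say that $A$ is
\emph{$(H,f)$-Noetherian} if $\Fb_{f}$ is a finitely generated ideal of $A_{f}$ for every $H$-stable ideal
$\Fb\subset A$.
\end{dfn}

In this case, every ascending chain of $H$-stable ideals becomes stationary after localization at $f$.

\begin{lem}\label{lem:module}
Let $A$ be an $H$-algebra, and let $M$ be a finitely generated $A$-module with a compatible rational
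$H$-action. Then $M$ has a finite filtration by $H$-stable submodules, with quotients of the form
$\BC_{\gamma}\otimes A/\Fb$ for characters $\gamma$ and $H$-stable ideals $\Fb$. If $A$ is $(H,f)$-Noetherian,
then $M'_{f}$ is finitely generated for every $H$-stable submodule $M'\subset M$.
\end{lem}

\begin{proof}
Take a finite-dimensional stable subspace that generates $M$. The submodules generated by the members of a
stable complete flag in it form the required filtration. The quotients of the induced filtration on $M'$ are,
up to a character, quotients of $H$-stable ideals of $A$. This gives the second assertion.
\end{proof}

\begin{lem}\label{lem:domain}
If a nonzero $H$-algebra $A$ is not a domain, then it contains nonzero eigenvectors $g_{1},g_{2}$ with
$g_{1}g_{2}=0$.
\end{lem}

\begin{proof}
Passing to a stable subalgebra, we may assume that $A$ is finitely generated and that $H$ is a connected
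algebraic group. If the nilradical is nonzero, then it contains an eigenvector $g$, and two suitable powers of
$g$ will do. Otherwise, $A$ has minimal primes $\Fp_{1},\dots,\Fp_{s}$ with $s\ge2$, and they are stable since
$H$ is connected. The stable ideals $\Fp_{1}$ and $\Fp_{2}\cap\cdots\cap\Fp_{s}$ are nonzero, and their product
is zero. Take an eigenvector in each.
\end{proof}

\begin{lem}\label{lem:Cohen}
Let $A$ be an $H$-algebra and $f\in A$. If $\Fp_{f}$ is finitely generated for every $H$-stable prime ideal
$\Fp$, then $A$ is $(H,f)$-Noetherian.
\end{lem}

\begin{proof}
Suppose not. The set of stable ideals $\Fb$ for which $\Fb_{f}$ is not finitely generated is closed under unions
of chains, so it has a maximal element $\Fp$. This ideal is proper and, by hypothesis, not prime. By
Lemma~\ref{lem:domain}, there are $g_{1},g_{2}\notin\Fp$ that are eigenvectors modulo $\Fp$ and satisfy
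$g_{1}g_{2}\in\Fp$. The ideals $\Fp+Ag_{1}$ and $(\Fp:g_{1})$ are stable and strictly contain $\Fp$. Hence the
outer terms of the exact sequence
\[
0\longrightarrow A/(\Fp:g_{1})\stackrel{g_{1}}{\longrightarrow}A/\Fp\longrightarrow
A/(\Fp+Ag_{1})\longrightarrow0
\]
become finitely presented $A_{f}$-modules after localization. So does the middle term. Thus $\Fp_{f}$ is finitely
generated, a contradiction.
\end{proof}

\begin{prop}\label{prop:Hilbert}
Let $A$ be an $(H,f)$-Noetherian $H$-algebra.
\begin{enumerate}
\item If $A\to A'$ is a homomorphism of $H$-algebras of finite type, then $A'$ is $(H,f)$-Noetherian.
\item The algebra $A$ is $(K,f)$-Noetherian for every congruence subgroup $K$.
\item The ring $A_{f}$ is coherent.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The algebra $A'$ is a quotient of $A\otimes\mathrm{Sym}(E)$ for a finite-dimensional $H$-module $E$. Using a
stable complete flag in $E$ and induction, we reduce to the case that $A'=A[t]$, where
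$g\cdot t\in\chi(g)t+A$ for $g\in H$, with $\chi$ a character. Let $\Fb\subset A[t]$ be a stable ideal, and let
$\Fc_{n}\subset A$ be the ideal of coefficients of $t^{n}$ in the elements of $\Fb$ of degree at most $n$. Since
$g\cdot(at^{n})=\chi(g)^{n}(g\cdot a)t^{n}+(\text{lower terms})$, the ideals $\Fc_{0}\subset\Fc_{1}\subset\cdots$
are stable. Hence the $(\Fc_{n})_{f}$ are finitely generated, and are equal to one another for $n\ge n_{0}$, say.
They are the ideals of leading coefficients of $\Fb_{f}\subset A_{f}[t]$. As in the usual proof of the Hilbert
basis theorem, lifts of generators of $(\Fc_{n})_{f}$ for $n\le n_{0}$ generate $\Fb_{f}$.

(2) Regard $A':=A\otimes\BC[H/K]$ as the algebra of regular maps $\varphi:H/K\to A$, with the action
$(g\varphi)(g')=g\cdot\varphi(g^{-1}g')$. By (1), it is $(H,f)$-Noetherian. For a $K$-stable ideal
$\Fb\subset A$, the set
\[
\Fb':=\{\varphi\in A'\mid\varphi(gK)\in g\cdot\Fb\ \text{ for all $g\in H$}\}
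\]
is an $H$-stable ideal of $A'$, and so $\Fb'_{f}$ is finitely generated. It is enough to show that evaluation at the
identity maps $\Fb'$ onto $\Fb$. Let $b\in\Fb$, and let $K'\subset K$ be a congruence subgroup of $H$ fixing $b$. The map
$H/K'\to H/K$ is a torsor under a unipotent group over an affine variety. Hence it has a regular section $s$, which we
may normalize by $s(1)=1$. The map $gK\mapsto s(gK)\cdot b$ belongs to $\Fb'$, and its value at the identity is $b$.

(3) Clearing denominators, it suffices to consider the localization of a map $A^{m}\to A^{n}$. The entries of its
matrix are fixed by a congruence subgroup $K$, so its kernel is a $K$-stable submodule of $A^{m}$. By (2) and
Lemma~\ref{lem:module}, applied to $K$, the localization of this kernel is finitely generated.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coh}.}
\label{subsec:prf1}

Let $f\in R$ be basic, and let $\Fp$ be an $(\bI\times T')$-stable prime ideal of $R$. If $f\in\Fp$, then
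$\Fp_{f}=R_{f}$. If $f\notin\Fp$, then $\Fp$ is finitely generated, by Lemma~\ref{lem:primes} and
Proposition~\ref{prop:linear}. Lemma~\ref{lem:Cohen} now shows that
\begin{equation}\label{eq:Noeth}
\text{$R$ is $(\bI\times T',f)$-Noetherian for every basic $f$.}
\end{equation}

(1) We may assume that $Y$ is affine. Set $A:=R(x)\otimes\BC[Y]$, with the trivial action on the second factor. By
\eqref{eq:Noeth} and Proposition~\ref{prop:Hilbert}\,(1), (3), the ring $A_{f}$ is coherent. As in \eqref{eq:Laurent},
it is a Laurent polynomial ring over $(A_{f})_{0}$, and hence faithfully flat over it. Kernels commute with flat base
change, and finite generation descends along faithfully flat maps. Therefore $(A_{f})_{0}$ is coherent. The spectra of
these rings cover $\bQ(x)\times Y$.

(2) By Proposition~\ref{prop:Hilbert}\,(2), the algebra $R$ is $(G_{n},f)$-Noetherian for every basic $f$. Fix $d$, and
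write $\CF|_{V_{d}}=\ti{M}|_{V_{d}}$ as in Section~\ref{subsec:sheaves}. There is an equivariant surjection
$E\otimes R\to M$ with $E$ a finite-dimensional $P$-graded $G_{n}$-module. By Lemma~\ref{lem:module}, its kernel defines a
sheaf of finite type. Thus $\CF|_{V_{d}}$ is finitely presented, and is coherent by (1). Since $d$ is arbitrary, $\CF$ is
coherent. An equivariant quasi-coherent subsheaf of $\CF$ comes, on $V_{d}$, from a stable submodule of $M$. It is of
finite type by Lemma~\ref{lem:module}, and hence coherent by what we have just shown. \qed

\begin{rem}\label{rem:cone}
The localization in \eqref{eq:Noeth} cannot be dropped, since the ideals $J_{t_{n\alpha_{i}^{\vee}}}$, $n\ge0$, form a
strictly increasing chain. We do not know whether the ring $R$ is coherent; this is not needed below.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:K}.}
\label{subsec:prf2}

Let $H$ be $\bI$ or $\ti{\bI}$, and set $\CC:=\Coh^{H}(\bQ)$. If $x\preceq y$ and $p_{y}\in V_{d}$, then
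$p_{x}\in V_{d}$. Hence we can enumerate $\Wp=\{x_{1},x_{2},\dots\}$ in such a way that $x_{j}\preceq x_{k}$ implies
$j\le k$, and that for each $d$ the elements $x$ with $p_{x}\in V_{d}$ form an initial segment. Let $U_{k}$ be the open
subset of $\bQ$ whose $\BC$-points are $\bigsqcup_{j\le k}\bI p_{x_{j}}$; it is obtained from some $V_{d}$ by removing
finitely many Schubert varieties. It is $H$-stable, and it is quasi-compact by Proposition~\ref{prop:linear}. We set
$U_{0}:=\emptyset$ and
\[
\CC_{k}:=\{\CF\in\CC\mid\CF|_{U_{k-1}}=0\}.
\]
Then $\CC=\CC_{1}\supset\CC_{2}\supset\cdots$ is a chain of Serre subcategories, and $\CO_{\bQ(x_{k})}\in\CC_{k}$.

\begin{lem}\label{lem:layer}
Every object of $\CC_{k}/\CC_{k+1}$ has finite length. The simple objects are the
$\BC_{\gamma}\otimes\CO_{\bQ(x_{k})}$, where $\gamma$ runs over the characters of $H$. They are pairwise
non-isomorphic, and each has endomorphism ring $\BC$.
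\end{lem}

\begin{proof}
Write $x:=x_{k}$ and $U:=U_{k}$, and let $\jmath:U\to\bQ$ be the inclusion, which is quasi-compact. Let $\CF\in\CC_{k}$,
and let $\CG\subset\CF|_{U}$ be an equivariant coherent subsheaf. The kernel of $\CF\to\jmath_{*}(\CF|_{U}/\CG)$ is an
equivariant quasi-coherent subsheaf extending $\CG$, and it is coherent by Theorem~\ref{thm:coh}\,(2). The restriction
functor $\CC_{k}/\CC_{k+1}\to\Coh^{H}(U)$ is exact and faithful. We have just seen that it is surjective on subobjects;
applying this to the graph of a morphism, we see that it is also full. So we may work on $U$.

Set $O:=\bQ(x)\cap U$; this is a reduced scheme with $O(\BC)=\bI p_{x}$. A nonzero homogeneous $H$-eigenvector in $R(x)$
vanishes nowhere on $O$, since otherwise it would vanish on the whole orbit. This has two consequences. First, every
nonzero $H$-stable graded ideal of $R(x)$ defines the unit ideal on $O$; so $\BC_{\gamma}\otimes\CO_{O}$ is simple.
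Second, the eigenvectors $\phi_{x,i}$ of Section~\ref{subsec:Q} identify each $\CO_{O}(\nu)$, $\nu\in P$, with some
$\BC_{\gamma}\otimes\CO_{O}$.

Let $\CF\in\CC_{k}$. The sheaf $\CF|_{U}$ is supported on $O$. Since $J_{x}$ is finitely generated and $U$ is
quasi-compact, it is annihilated by a power of $J_{x}$. Hence it has a finite filtration whose quotients come from
finitely generated equivariant graded $R(x)$-modules. Lemma~\ref{lem:module} for $H\times T'$, together with the two
consequences above, refines it to a finite filtration with quotients $\BC_{\gamma}\otimes\CO_{O}$.

Finally, a morphism $\BC_{\gamma}\otimes\CO_{O}\to\BC_{\gamma'}\otimes\CO_{O}$ is given by a function on $O$ that is an
$H$-eigenvector. If the function is nonzero, then it is nonzero at $p_{x}$. Since the maximal torus of $H$ fixes $p_{x}$,
we get $\gamma=\gamma'$, and the function is constant.
\end{proof}

We now apply Quillen's d\'evissage and localization theorems \cite[Sect.~5, Theorems~4 and 5]{Qu}. Let $\mathcal{T}$ be
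the category of finite direct sums of one-dimensional $H$-modules, so that $K_{0}(\mathcal{T})=\Lambda_{H}$. Consider the
exact functor $\mathcal{T}\to\CC_{k}$ given by $E\mapsto E\otimes\CO_{\bQ(x_{k})}$. By Lemma~\ref{lem:layer}, it identifies
$\mathcal{T}$ with the category of semisimple objects of $\CC_{k}/\CC_{k+1}$. By d\'evissage, the composite
\[
K_{n}(\mathcal{T})\to K_{n}(\CC_{k})\to K_{n}(\CC_{k}/\CC_{k+1})
\]
is an isomorphism for every $n$. So in the localization sequence
\[
K_{1}(\CC_{k})\to K_{1}(\CC_{k}/\CC_{k+1})\to K_{0}(\CC_{k+1})\to K_{0}(\CC_{k})\to
K_{0}(\CC_{k}/\CC_{k+1})\to0,
\]
the first map is surjective and the fourth is split. Therefore
\begin{equation}\label{eq:split}
K_{0}(\CC_{k})=\Lambda_{H}[\CO_{\bQ(x_{k})}]\oplus K_{0}(\CC_{k+1}),
\end{equation}
where the first summand is free of rank one.

If $\CF_{k}\in\CC_{k}$ for $k\ge1$, then $\bigoplus_{k}\CF_{k}$ is coherent, because the sum is finite on each $U_{n}$.

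\begin{lem}\label{lem:sum}
There is a homomorphism $\Sigma:\prod_{k\ge1}K_{0}(\CC_{k})\to K_{0}(\CC)$ that sends $([\CF_{k}]-[\CG_{k}])_{k}$ to
$[\bigoplus_{k}\CF_{k}]-[\bigoplus_{k}\CG_{k}]$.
\end{lem}

\begin{proof}
We must show that $[\bigoplus\CF_{k}]=[\bigoplus\CG_{k}]$ if $[\CF_{k}]=[\CG_{k}]$ in $K_{0}(\CC_{k})$ for all $k$. In the
free abelian group on isomorphism classes, $\CF_{k}-\CG_{k}$ is a signed sum of defining relations of $K_{0}(\CC_{k})$.
Collecting the relations of each sign into a direct sum, we obtain exact sequences $0\to X_{k}\to Y_{k}\to Z_{k}\to0$ and
$0\to X_{k}'\to Y_{k}'\to Z_{k}'\to0$ in $\CC_{k}$ such that
\[
\CF_{k}\oplus X_{k}\oplus Z_{k}\oplus Y_{k}'\cong\CG_{k}\oplus X_{k}'\oplus Z_{k}'\oplus Y_{k}.
\]
The direct sums over $k$ of these sequences and isomorphisms lie in $\CC$, and give the required equality.
\end{proof}

The map in Theorem~\ref{thm:K} is $\Phi(a):=\Sigma\bigl((a_{x_{k}}[\CO_{\bQ(x_{k})}])_{k}\bigr)$, which is
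$\Lambda_{H}$-linear. For every $k$, we have
\[
\Phi(a)\in\sum_{j\le k}a_{x_{j}}[\CO_{\bQ(x_{j})}]+K_{0}(\CC_{k+1}).
\]
By \eqref{eq:split}, it follows that
\begin{equation}\label{eq:local}
\Phi(a)\in K_{0}(\CC_{k+1})\quad\Longrightarrow\quad a_{x_{1}}=\cdots=a_{x_{k}}=0.
\end{equation}
In particular, $\Phi$ is injective. Now let $\kappa_{1}\in K_{0}(\CC)$. Using \eqref{eq:split}, define
$a_{x_{k}}\in\Lambda_{H}$ and $\kappa_{k+1}\in K_{0}(\CC_{k+1})$ recursively by
$\kappa_{k}=a_{x_{k}}[\CO_{\bQ(x_{k})}]+\kappa_{k+1}$. Applying $\Sigma$, we get
\[
\Sigma\bigl((\kappa_{k})_{k\ge1}\bigr)=\Phi(a)+\Sigma\bigl((\kappa_{k+1})_{k\ge1}\bigr).
\]
By the definition of $\Sigma$, the left-hand side is also equal to
$\kappa_{1}+\Sigma\bigl((\kappa_{k+1})_{k\ge1}\bigr)$. Hence $\kappa_{1}=\Phi(a)$, and $\Phi$ is surjective. \qed

\subsection{Proofs of Theorem~\ref{thm:ch} and the corollaries.}
\label{subsec:prf3}

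For $y=wt_{\xi}\in\Wp$, define a linear function of $\mu$ by
\[
s_{y}(\mu):=\hgt(\mu-y\mu)=\pair{\mu}{h-w^{-1}h+\xi}.
\]
The affine Weyl group acts freely on the orbit of $h$, so these functions are pairwise distinct. For dominant $\mu$, we have
\begin{equation}\label{eq:slope}
s_{y}(\mu)\ge\pair{\mu}{\xi}\ge|y|\,m(\mu).
\end{equation}
Every weight $\gamma$ of $R(y)_{\mu}$ satisfies $\hgt(\gamma+\mu)\ge s_{y}(\mu)$. Equality holds only for $\gamma=-y\mu$,
which has multiplicity one.

Fix $c\ge1$. We call $M\in\CM$ \emph{good} if the family \eqref{eq:asym} is $c$-small when the $a_{y}$ are the coefficients of
$[\ti{M}]$. The family \eqref{eq:asym} is then additive in $M$. So if two terms of a short exact sequence in $\CM$ are good,
then so is the third. Goodness is also preserved by twisting with a character. Each $R(y)$ is good: this is trivial if $|y|<c$,
and follows from \eqref{eq:slope} otherwise.

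\begin{lem}\label{lem:small}
If $M\in\CM$ and $\ti{M}|_{V_{c}}=0$, then $M$ is good.
\end{lem}

\begin{proof}
The set $V_{c}$ is one of the $U_{k}$. By \eqref{eq:Vd} and \eqref{eq:local}, we have $a_{y}=0$ for $|y|<c$. So we must show that
$(\ch M_{\mu})_{\mu}$ is $c$-small. Let $\Fa_{i}\subset R$ be the ideal generated by $R_{\vpi_{i}}^{\le c}$. Since $M$ and the
$\Fa_{i}$ are finitely generated, the hypothesis implies that $\prod_{i}\Fa_{i}^{n}$ annihilates $M$ for some $n$.

Choose finitely many homogeneous weight vectors that generate $M$. The space $M_{\mu}$ is spanned by the products of a generator,
of degree $\nu$ say, with $\pair{\mu-\nu}{\alpha_{i}^{\vee}}$ weight vectors from $R_{\vpi_{i}}$ for each $i$. A weight $\gamma$ of
$R_{\vpi_{i}}$ satisfies $\gamma+\vpi_{i}\in d\delta+Q^{+}$ for some $d\ge0$, and then $\hgt(\gamma+\vpi_{i})\ge d$. In a nonzero
product, there is an $i$ for which fewer than $n$ of the factors from $R_{\vpi_{i}}$ have $d\le c$. Hence the weight $\gamma'$ of
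the product satisfies
\[
\hgt(\gamma'+\mu)\ge c\,\bigl(\pair{\mu-\nu}{\alpha_{i}^{\vee}}-n\bigr)-C',
\]
where $C'$ depends only on the generators. The lemma follows.
\end{proof}

\begin{prop}\label{prop:good}
Every $M\in\CM$ is good.
\end{prop}

\begin{proof}
In this proof, ``stable'' and ``eigenvector'' refer to $\ti{\bI}\times T'$. Suppose that some module is not good. Consider the stable
ideals $\Fb\subset R$ that annihilate a module in $\CM$ that is not good. By \eqref{eq:Noeth} and the quasi-compactness of $V_{c}$, we
can choose such a $\Fb$ with $\ti{\Fb}|_{V_{c}}$ maximal. Let $M$ be a module annihilated by $\Fb$ that is not good. Let $\ol{\Fb}$ be
the kernel of $R\to\Gamma_{*}(V_{c},\CO_{\bQ}/\ti{\Fb})$. It is a stable ideal, and is the largest graded ideal that defines the same
sheaf as $\Fb$ on $V_{c}$. By Lemma~\ref{lem:small}, we have $\ol{\Fb}\ne R$.

Any finite subset of $\ol{\Fb}$ lies in a finitely generated stable ideal $\Fc\subset\ol{\Fb}$. The module $\Fc M$ belongs to $\CM$, and
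its sheaf vanishes on $V_{c}$. By Lemma~\ref{lem:small}, the quotient $M/\Fc M$ is not good. Replacing $(\Fb,M)$ by
$(\Fb+\Fc,M/\Fc M)$, we may therefore assume that $\Fb$ contains any prescribed finite subset of $\ol{\Fb}$.

\paragraph{Case 1.}
Assume that $\ol{\Fb}$ is not prime. By Lemma~\ref{lem:domain}, there are homogeneous elements $g_{1},g_{2}\notin\ol{\Fb}$ that are
eigenvectors modulo $\ol{\Fb}$ and satisfy $g_{1}g_{2}\in\ol{\Fb}$. The translates of $g_{1}$ and $g_{2}$ span a finite-dimensional space.
So we may assume that $g_{1},g_{2}$ are eigenvectors modulo $\Fb$, and that $g_{1}g_{2}\in\Fb$. Then $g_{1}M$ and $M/g_{1}M$ belong to
$\CM$, and are annihilated by the stable ideals $\Fb+Rg_{2}$ and $\Fb+Rg_{1}$, respectively. Both ideals define sheaves on $V_{c}$ strictly
larger than $\ti{\Fb}$. By maximality, both modules are good. Hence $M$ is good, a contradiction.

\paragraph{Case 2.}
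Assume that $\ol{\Fb}$ is prime. Since it does not define the unit ideal on $V_{c}$, it omits some basic element. Thus $\ol{\Fb}=J_{y}$ for
some $y$, by Lemma~\ref{lem:primes}. This ideal is finitely generated, so we may assume that $\Fb=J_{y}$. By maximality, every
$R(y)$-module in $\CM$ that is annihilated by a nonzero stable ideal of $R(y)$ is good. In particular, the last term of the exact sequence
\[
0\longrightarrow\BC_{-y\vpi_{i}}\otimes R(y)(\nu-\vpi_{i})\stackrel{\phi_{y,i}}{\longrightarrow}R(y)(\nu)
\longrightarrow\bigl(R(y)/(\phi_{y,i})\bigr)(\nu)\longrightarrow0
\]
is good for all $\nu\in P$ and $i\in I$. Since $R(y)$ is good, it follows that $R(y)(\nu)$ is good for all $\nu\in P$. So all quotients of
the filtration of the $R(y)$-module $M$ in Lemma~\ref{lem:module} are good. Hence $M$ is good, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ch}.]
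The ``only if'' part is Proposition~\ref{prop:good}. For the ``if'' part, it is then enough to prove the following: if $(b_{y})$ is a family
in $\BZ[P][q^{\pm1}]$ such that
\[
g_{c,\mu}:=\sum_{|y|<c}b_{y}\ch R(y)_{\mu}
\]
is $c$-small for every $c$, then all $b_{y}$ are zero.

Suppose that $Y:=\{y\mid b_{y}\ne0\}$ is nonempty. Let $\nu$ range over the real weights with $1\le\pair{\nu}{\alpha_{i}^{\vee}}\le2$ for all
$i$. By \eqref{eq:slope}, all the $y\in Y$ that minimize $s_{y}(\nu)$ for some such $\nu$ lie in a fixed finite set. Since the functions $s_{y}$
are distinct, there is a rational $\nu$ with a unique minimizer $y_{0}\in Y$. After scaling, we have $\nu\in P^{+}$ and $m(\nu)\ge1$. Take
$c>s_{y_{0}}(\nu)$; then $c>|y_{0}|$ by \eqref{eq:slope}. For large $n$, the terms of least height in the finite sum $g_{c,n\nu}$ come from
$y_{0}$ alone. They are the terms of least height in $b_{y_{0}}$, multiplied by $e^{-ny_{0}\nu}$. Their exponents $\gamma$ satisfy
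$\hgt(\gamma+n\nu)=n\,s_{y_{0}}(\nu)+C_{0}$, with $C_{0}$ independent of $n$. But $c$-smallness requires $\hgt(\gamma+n\nu)\ge cn-C$ for all $n$,
which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:PC}.]
Take $M:=R(x)(\lambda)\in\CM$. Then $\ti{M}=\CO_{\bQ(x)}(\lambda)$ and $M_{\mu}=\BW_{x}(\lambda+\mu)^{*}$. Let $a_{y}$ be the coefficient of
$[\CO_{\bQ(y)}]$ in either \eqref{eq:PC1} or \eqref{eq:PC2}. In both cases $a_{y}\in\BZ[P][q^{\pm1}]$, and the heights of the exponents in
$a_{y}$ are bounded below independently of $y$. We claim that
\begin{equation}\label{eq:exact}
\ch M_{\mu}=\sum_{y\in\Wp}a_{y}\ch R(y)_{\mu}\qquad\text{for all $\mu\in P^{+}$}.
\end{equation}
For \eqref{eq:PC1}, this is the dual of \eqref{eq:KNS}. For \eqref{eq:PC2}, we combine \eqref{eq:ch} with \eqref{eq:NNS} and dualize, to obtain
\begin{align*}
\ch M_{\mu}={}&q^{\pair{\lambda}{\xi}}\prod_{i\in I}\prod_{k=1}^{\pair{\lambda}{\alpha_{i}^{\vee}}}
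 \bigl(1-q^{k+\pair{\mu}{\alpha_{i}^{\vee}}}\bigr)^{-1}\\
&\times\sum_{\eta\in\QLS(\lambda)}e^{-\wt(\eta)}q^{-\deg_{w\lambda}(\eta)}
 \ch R(\iota(\eta,w)t_{\xi+\zeta(\eta,w)})_{\mu}.
\end{align*}
This is \eqref{eq:exact}, because $q^{\pair{\mu}{\alpha_{i}^{\vee}}}\ch R(y)_{\mu}=\ch R(yt_{\alpha_{i}^{\vee}})_{\mu}$. By \eqref{eq:slope}, the
part of the sum \eqref{eq:exact} with $|y|\ge c$ is $c$-small. Theorem~\ref{thm:ch} now gives both formulas.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:QK}.]
The map is bijective by Theorem~\ref{thm:K}. The functors $(\imath_{\xi})_{*}$ and $\CF\mapsto\CF\otimes\CO(\lambda)$ are exact, commute with direct
sums, and do not move the support of $\CO_{\bQ(x)}$ outside $\bQ(x)$. By Lemma~\ref{lem:sum}, the induced operators can therefore be applied
termwise to the sums \eqref{eq:sum}. The assertion on $\mathsf{Q}^{\xi}$ follows from $\imath_{\xi}(\bQ(x))=\bQ(xt_{\xi})$.

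The forgetful functor $\Coh^{\ti{\bI}}(\bQ)\to\Coh^{\bI}(\bQ)$ sets $q=1$ in the coefficients of \eqref{eq:sum}. So \eqref{eq:PC1} shows that, under
$[\CO_{\bQ(x)}]\leftrightarrow\mathbf{o}_{x}$, tensoring with $\CO(\vpi_{i})$ acts on $K_{0}(\Coh^{\bI}(\bQ))$ as the operator $\Xi(\vpi_{i})$ in
\eqref{eq:Xi}. Hence tensoring with $\CO(-\vpi_{i})$ acts as $\Xi(\vpi_{i})^{-1}$, and Theorem~\ref{thm:Kato} finishes the proof.
\end{proof}

\end{document}
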